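# No small supercritical solitary water waves with weak surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional gravity–capillary water wave problem has no small solitary waves with Froude number $F\ge1$, for any Bond number in $(0,1/3)$. This was previously known only for Bond numbers close to $1/3$. A sequence of such waves would produce a solution of a differential–difference equation that is regular and decaying in a half-plane. A positivity property in the Borel plane shows that no such solution exists.

## 1. Introduction

Consider steady irrotational waves of speed $c$ on water of depth $h_0$, with gravity $g_0$ and kinematic surface tension $\sigma_0$. The Froude and Bond numbers are $F=c/\sqrt{g_0h_0}$ and $\tau=\sigma_0/(g_0h_0^2)$. Put
$$\alpha=F^{-2},\qquad \beta=\tau F^{-2},$$
and scale the depth and speed to $1$.

A *solitary wave* consists of a function $\eta\in C^2(\mathbb R)$, with $\eta>-1$ and $\eta\not\equiv0$, and a harmonic function $\psi\in C^1(\overline\Omega)$ on $\Omega=\{0<Y<1+\eta(X)\}$. They must satisfy $\psi=0$ on $Y=0$ and
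$$\psi=1,\qquad \tfrac12|\nabla\psi|^2+\alpha\eta-\beta\kappa=\tfrac12\qquad\text{on }Y=1+\eta(X),\tag{1}$$
where $\kappa=\eta_{XX}(1+\eta_X^2)^{-3/2}$. We also require that $\eta,\eta_X\to0$ and $\nabla\psi\to(0,1)$ uniformly as $|X|\to\infty$.

### Previous results

For $0<\tau<1/3$ and $F$ slightly above $1$, the Korteweg–de Vries approximation predicts a solitary wave of elevation. This wave resonates with a linear capillary wave.

Beale [2], Sun [13], and Iooss and Kirchgässner [8] constructed *generalized* solitary waves, which tend to small periodic ripples at infinity. Sun and Shen [15] and Lombardi [10] showed that the ripples can be exponentially small. The remaining question is whether they can vanish.

- Amick and McLeod [1] proved nonexistence for the fifth-order KdV model.
- Lombardi [11] proved nonexistence for generic reversible systems with this resonance. Such a result does not decide any particular equation.
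- For the water wave problem itself, the best result is due to Sun [14]: there are no small solitary waves of this kind **when $\tau$ is sufficiently close to $1/3$**.
- Champneys, Vanden-Broeck and Lord [3] discuss the open problem on the whole interval and the scope of Sun's theorem. They give numerical evidence of nonexistence for $9/50<\tau<1/3$, supporting the asymptotics of Yang and Akylas [16].

### The new result

We settle the small-amplitude problem on the whole interval.

**Theorem 1.** *For every compact set $I\subset(0,1/3)$ there is $\delta>0$ such that there is no solitary wave with*
$$\tau\in I,\qquad F\ge1,\qquad \sup|\eta|\le\delta .$$

No Bond numbers are exceptional. We assume no symmetry, sign, number of crests, rate of decay, or smallness of derivatives. The condition on $F$ cannot be dropped, since small solitary wave packets exist for some $F<1$ [7]. The theorem says nothing about large waves.

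### Method

A related idea appears in Costin [4]. For nonlinear ODEs of order at most two, he shows that the singularities of a decaying solution mirror those of its Borel transform. In particular, a solution can be regular near both anti-Stokes directions only if the Stokes constant vanishes.

We use an analogous principle as an obstruction to solitary waves. Decay at *both* ends of the channel yields a solution of an inner equation that is regular in a full half-plane (Sections 2–5). Its Borel transform is therefore continuous on the positive axis. The main new step (Section 6) is a choice of unknowns for which every kernel of the Borel-transformed equation is positive. This forces a singularity at the capillary wavenumber.

Inner equations and their Borel analysis go back to Kruskal and Segur [9] and to Pomeau, Ramani and Grammaticos [12]. A sign argument for a Stokes constant appears for the Hénon map in [6]. The square root of the conformal derivative is a known useful variable for capillary flows; see [5]. The proof below is self-contained.

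## 2. Formulation and a priori bounds

### Multipliers and norms

Let $D=-i\partial_x$ and $\nu=1/4$. (A smaller $\nu$ is used once, at the end of Section 3.) For $j=1,2,3$ set
$$\|u\|_{x,j}=\|e^{-j\nu|\cdot-x|}u\|_{H^1(\mathbb R)},\qquad \|u\|=\sup_x\|u\|_{x,1}.$$
The last norm defines the complex uniformly local Sobolev space $\mathcal X=H^1_{\rm ul}$.

Call a symbol *admissible* if it is bounded and holomorphic in $|\operatorname{Im}k|<4\nu$. By the Paley–Wiener theorem, an admissible multiplier is bounded on $e^{-j\nu|x|}L^2$. By duality it is bounded on $e^{j\nu|x|}L^2$. It commutes with translations and derivatives, so it is bounded for all the norms above and for their $L^2$ analogues. We also have
$$\|uv\|_{x,j}\le C\|u\|\|v\|_{x,j},\qquad \|uv\|_{x,j+l}\le C\|u\|_{x,j}\|v\|_{x,l}.$$

Suppose $\Phi(P)$ is built from $P$ by sums, products, admissible multipliers and entire functions, and that its Taylor series starts with a quadratic term $\Phi_2$. Estimating the series term by term gives, for $\|P\|,\|\tilde P\|\le1$,
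$$
\begin{aligned}
\|\Phi(P)-\Phi(\tilde P)\|_{x,1}&\le C(\|P\|+\|\tilde P\|)\|P-\tilde P\|_{x,1},\\
\|\Phi(P)-\Phi(\tilde P)\|_{x,2}&\le C(\|P\|_{x,1}+\|\tilde P\|_{x,1})\|P-\tilde P\|_{x,1},\\
\|\Phi(P)-\Phi_2(P)\|_{x,3}&\le C\|P\|_{x,1}^3 .
\end{aligned}\tag{2}
$$

### Conformal variables

The maximum principle and Hopf's lemma give $\psi_Y>0$ on $\overline\Omega$. The complex potential $w=x+it$, with $t=\psi$, maps $\Omega$ conformally onto $0<t<1$. Let $Z(w)=X+iY$ be its inverse and put $f=\log Z'$.

By reflection, $f$ is holomorphic in $|t|<1$. It is continuous up to the boundary, is real on $\mathbb R$, tends to $0$ at infinity, and satisfies $|\operatorname{Im}f|<\pi/2$. Write
$$f(x+i)=P(x)+i\theta(x).$$
Then $\theta=\arctan\eta_X$ and $\kappa=e^{-P}\theta'$. Regarding $\eta$ as a function of $x$, we have
$$1+\eta(x)=\tfrac12\int_{-1}^1e^{f(x+it)}dt,\qquad \sinh P+\beta\theta'=\alpha e^P\eta .\tag{3}$$
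The second equation is the Bernoulli condition in (1).

Let $u$ be bounded and continuous on $|t|\le1$, holomorphic inside, and real on $\mathbb R$. Then
$$u(\cdot+it)=e^{-tD}\operatorname{sech}(D)\operatorname{Re}u(\cdot+i).\tag{4}$$
To see this, write $\operatorname{Re}u(\cdot+i)=\frac12[u(\cdot+i)+u(\cdot-i)]$, apply the Fourier transform to $ue^{-\epsilon w^2}$, and let $\epsilon\to0$.

With $T=i\tanh D$ and $M=D^{-1}\tanh D$, it follows that
$$\theta=TP,\qquad \eta=M(e^P\cos\theta-1),\qquad P=\operatorname{sech}(D)(f|_{\mathbb R})-T\theta .\tag{5}$$
Thus (3) becomes
$$L(D)P=N(P),\tag{6}$$
where
$$L(k)=1-(\alpha+\beta k^2)\frac{\tanh k}{k},$$
$$N(P)=\alpha e^PM(e^P\cos TP-1)-\alpha MP+P-\sinh P .$$
The map $N$ commutes with translations and with the reflection $x\mapsto-x$. Its Taylor series starts with
$$N_2(P)=\alpha P\,MP+\tfrac\alpha2M\big(P^2-(TP)^2\big).$$

We also need conservation of flow force. Put $J(x)=\frac12\int_{-1}^1e^{-f(x+it)}dt$. Then $J'=-e^{-P}\sin\theta$ and $\eta'=e^P\sin\theta$. Multiplying the Bernoulli condition by $2\eta'$ and integrating gives
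$$J=1-\eta+\alpha\eta^2-2\beta(1-\cos\theta).\tag{7}$$
Equivalently,
$$\int_{-1}^1(\cosh f(x+it)-1)\,dt-\alpha\eta^2+2\beta(1-\cos\theta)=0.\tag{8}$$

### Two a priori bounds

**Lemma 2.** *For each $\tau_0>0$ there is $\alpha_0>0$ such that every solitary wave with $\tau\ge\tau_0$, of any amplitude, has $\alpha\ge\alpha_0$.*

*Proof.* We may assume $\alpha\le1/4$. At a positive maximum of $\eta$ we have $\kappa\le0$, so (1) gives $\alpha\eta\le1/2$. Hence $\alpha(1+\eta)\le3/4$ everywhere, and (7) gives $(1+\eta)J\le1-\eta^2/4$.

On the other hand, Cauchy–Schwarz gives
$$(1+\eta)J\ge\Big(\int_0^1\cos\operatorname{Im}f\,dt\Big)^2\ge1-\int_0^1(\operatorname{Im}f)^2dt .$$
Therefore $\eta(x)^2\le4\int_0^1|f(x+it)|^2dt$.

Let $\varphi(w)=\operatorname{sech}^2(w/4)$ and $|u|_*^2=\int_{\mathbb R}|u|^2\varphi\,dx$. Apply Plancherel's theorem to $f(w)\operatorname{sech}(w/4)$, using $k^{-1}\sinh2k\le C_\epsilon+\epsilon\cosh 2k$. This gives, for every $\epsilon>0$,
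$$|\eta|_*^2\le C_\epsilon|f|_*^2+\epsilon\,|P+i\theta|_*^2 .$$
By (5), $|P|_*\le C(|f|_*+|\theta|_*)$.

Multiply (8) by $\varphi$, integrate in $x$, and shift the contour in the first term. Since
$$\int_{-1}^1\varphi(x-it)\,dt=\frac{8\sin(1/2)}{\cosh(x/2)+\cos(1/2)}\ge\varphi(x),$$
we obtain, after renaming $\epsilon$,
$$|f|_*^2+\alpha\tau|\theta|_*^2\le C\alpha|\eta|_*^2\le\alpha\big(C_\epsilon|f|_*^2+\epsilon|\theta|_*^2\big).$$
Take $\epsilon=\tau_0$. As $f\not\equiv0$, we get $\alpha\ge1/C_{\tau_0}$. ∎

**Lemma 3.** *Suppose $\alpha\le1$, $\beta\ge\beta_0>0$, and $\delta=\sup|\eta|$ is sufficiently small in terms of $\beta_0$. Then $\|P\|\le C(\beta_0)\sqrt\delta$, and $\|P\|_{x,1}\to0$ as $|x|\to\infty$.*

*Proof.* By (1), $\kappa\ge-1/\beta$. Also $(\cos\theta)_X=-\kappa\eta_X$. From a point where $\eta_X>0$, integrate to the right, up to the first zero of $\eta_X$ or to infinity. From a point where $\eta_X<0$, integrate to the left. In both cases
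$$1-\cos\theta\le2\delta/\beta .$$

The harmonic function $\operatorname{Im}(Z-w)$ is bounded by $\delta$ in $|t|<1$, so $|f|\le C\delta$ on $\mathbb R$. Formula (4) for $u=\cosh2f$ reads
$$\cosh2f(x)=\int_{\mathbb R}\frac{\cosh2P(y)\cos2\theta(y)}{2\cosh(\pi(y-x)/2)}\,dy .$$
The kernel is positive and has mass one. Hence $\sinh P=O(\sqrt\delta)$ in $L^2_{\rm ul}$. By (3), the same holds for $\theta'$.

The last identity in (5) now gives the bound on $\|P\|$. It also gives the decay, because $f$, $\theta$ and $\theta'$ tend to zero. ∎

**Standing assumption.** Suppose Theorem 1 is false. By Lemmas 2 and 3 there is a sequence of solitary waves with $\alpha\le1$ such that
$$0<\|P\|\to0,\qquad(\alpha,\beta)\to(\alpha_*,\beta_*)\in(0,1]\times(0,\tfrac13).$$
We omit the index and discard finitely many terms when needed. Constants are uniform along the sequence unless a dependence is shown.

## 3. Reduction to four modes

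Assume first that $\alpha_*=1$. Write $L(k)=\ell(k^2)$. The partial fraction expansion of $\coth$ gives
$$L(k)=\frac{\tanh k}{k}\Big[1-\alpha+k^2\big(S(k^2)-\beta\big)\Big],\qquad S(z)=\sum_{n\ge1}\frac2{z+n^2\pi^2}.$$
The function $S$ is nonreal off the real axis. It has negative derivative on $(-\pi^2,\infty)$, with $S(0)=1/3$ and $S(\infty)=0$. So at the limiting parameters, the zeros of $L$ in $|\operatorname{Im}k|\le1$ are a double zero at $0$ and two simple real zeros $\pm\omega_*$.

Since $\ell(0)=1-\alpha\ge0$, the zeros along the sequence are $\pm i\mu$ and $\pm\omega$, with $0\le\mu\to0$ and $\omega\to\omega_*>0$. The numbers
$$c_1=1/\ell'(-\mu^2),\qquad c_2=-1/\ell'(\omega^2)$$
have finite positive limits. Define
$$m_a=\frac{c_1L}{k^2+\mu^2},\qquad m_b=\frac{c_2L}{\omega^2-k^2},\qquad m_0=\frac1L-\frac{c_1}{k^2+\mu^2}-\frac{c_2}{\omega^2-k^2}.$$
These symbols are holomorphic in the strip and uniformly $O((1+|k|)^{-1})$. The bound is clear for large $|k|$, and the maximum principle gives it elsewhere.

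For any solution $P\in\mathcal X$ of (6), possibly complex, put
$$a=m_a(D)P,\qquad b=m_b(D)P,\qquad V=(b,b'),\qquad U=(a,a',b,b').$$
Then $|U(x)|\le C\|P\|_{x,1}$, and with $N=N(P)$,
$$P=a+b+m_0(D)N,\qquad a''=\mu^2a-c_1N,\qquad b''=-\omega^2b+c_2N.\tag{9}$$
Let $\mathcal A$ be the matrix of the linear part of this system for $U$. For $U\in\mathbb C^4$ set
$$(\Lambda U)(y)=a\cosh\mu y+a'\frac{\sinh\mu y}{\mu}+b\cos\omega y+b'\frac{\sin\omega y}{\omega}.$$
Formulas at $\mu=0$ are understood as limits.

**Lemma 4.** *There is $\delta_0>0$ such that any complex solutions $P,\tilde P$ of (6) with norms at most $\delta_0$ satisfy, for all $x$,*
$$\|P-\tilde P\|_{x,1}\le C|U(x)-\tilde U(x)|,\tag{10}$$
$$\|P(x+\cdot)-\Lambda U(x)\|_{0,2}\le C|U(x)|^2 .\tag{11}$$
*Moreover, there is a real constant $n_0\to3/2$ such that, pointwise,*
$$N=n_0a^2+E,\qquad |E|\le C\big(|a'|^2+|a||V|+|V|^2+|a|^3\big).\tag{12}$$

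*Proof.* Variation of constants in (9) gives
$$P(x+y)-(\Lambda U(x))(y)=\int_0^yK(y-z)N(x+z)\,dz+(m_0(D)N)(x+y),$$
where $K(y)=c_2\omega^{-1}\sin\omega y-c_1\mu^{-1}\sinh\mu y$. We have $K(0)=0$ and $|K|+|K'|\le Ce^{\nu|y|/2}$. In the integral, $|y|=|y-z|+|z|$. Young's inequality therefore gives
$$\|P(x+\cdot)-\Lambda U(x)\|_{0,j}\le C\|N\|_{x,j},\qquad j=1,2.$$
The same estimate holds for the difference of two solutions.

For $j=1$, the first line of (2) lets us absorb the right side when $\delta_0$ is small. This proves (10), and in particular $\|P\|_{x,1}\le C|U(x)|$. The case $j=2$ then gives (11).

By (2), (10) and (11), every map $\Phi$ as in (2) satisfies
$$\Phi(P)(x)=\Phi_2(\Lambda U(x))(0)+O(|U(x)|^3).\tag{13}$$
Take $\Phi=N$. By reflection symmetry, the quadratic form $N_2(\Lambda U)(0)$ has no $aa'$ term. Its $a^2$ coefficient is $n_0=N_2(\cosh\mu\,\cdot)(0)$, which tends to $3/2$. This proves (12). ∎

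Next apply (13) to the flow force identity (8). Write $t_k=\tanh k$. The quadratic part of (8) has the symmetric bilinear symbol
$$\frac{t_k+t_l}{k+l}-(\alpha+\beta kl)\frac{t_kt_l}{kl}=\frac{t_lL(k)+t_kL(l)}{k+l}.$$
If $k$ and $l$ are zeros of $L$, this vanishes unless $l=-k$. In that case it equals $-2k\,t_k\,\ell'(k^2)$. Our solitary waves therefore satisfy
$$\frac{\tan\mu}{c_1\mu}\,(a'^2-\mu^2a^2)=\frac{\tanh\omega}{c_2\omega}\,(b'^2+\omega^2b^2)+O(|U|^3).\tag{14}$$

**The case $\alpha_*<1$ is impossible.** In this case $(1-\alpha)k^{-2}+S(k^2)-\beta$ has negative derivative for $k>0$, and $L$ has just two real zeros $\pm\omega$, both simple. Choose $\nu$ so small that these are its only zeros in $|\operatorname{Im}k|\le4\nu$.

Repeat the argument above with all terms involving $a$ or $c_1$ omitted. Then (14) says $|V|^2\le C|V|^3$. Hence $V=0$, and (10) gives $P=0$, a contradiction.

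From now on $\alpha_*=1$. Put $\gamma=\frac23c_1n_0$, which tends to $\gamma_*=(\frac13-\beta_*)^{-1}$. Then
$$a''=\mu^2a-\tfrac32\gamma a^2-c_1E.\tag{15}$$

## 4. The wave on the real axis

**Proposition 5.** *We have $\mu>0$. After a translation, $P$ is even, and for each fixed wave in the sequence*
$$U(x)=a_+e^{-\mu x}\big((1,-\mu,0,0)+o(1)\big)\quad(x\to+\infty),\qquad a_+=\frac{4\mu^2}{\gamma}(1+O(\mu)).\tag{16}$$

*Proof.* **Sign and size.** The vector $U$ is real, is uniformly small, and tends to $0$ at infinity. By (14),
$$\mu^2a^2+|V|^2\le C(a'^2+|a|^3).\tag{17}$$
By (10), $U$ never vanishes. So $a$ and $a'$ have no common zero.

From (12) and (17) we get $|E|\le C(a'^2+|a||a'|+|a|^{5/2})$. Hence (15) yields
$$a''\le\mu^2a-\gamma a^2+Ca'^2 .$$
This excludes a negative minimum. A zero of $a$ would then be a critical point, so $a>0$ everywhere.

The function $u=a'/a$ satisfies
$$u'\le\mu^2-\gamma a-\tfrac12u^2\quad\text{on }\mathbb R.$$
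If $|u|>\sqrt2\mu$ at some point, then $u$ blows up in finite forward or backward time. Thus $|u|\le\sqrt2\mu$. Since $a$ is not constant, $\mu>0$.

On an interval of length $1/\mu$, the function $a$ varies by a bounded factor. Integrating the inequality for $u'$ over such an interval gives $a\le C\mu^2$. Consequently $|V|\le C\mu a$ and $|E|\le C\mu a^2$.

**Profile.** The bounded positive function $A(y)=\gamma\mu^{-2}a(y/\mu)$ satisfies
$$A''=A-\tfrac32A^2+O(\mu A^2).$$
By (17), there is a fixed $c_0\in(0,1)$ such that $A'\ne0$ wherever $A\le c_0$. The critical points of $A$ thus form a nonempty compact set. Translate the first one to $0$.

On any half-line where $A$ is monotone, integration from infinity gives
$$A'^2=A^2-A^3+O(\mu A^3).\tag{18}$$
In particular $A(0)=1+O(\mu)$.

Fix $y_1>0$ with $\operatorname{sech}^2(y_1/2)<c_0$. Gronwall's inequality gives $A=\operatorname{sech}^2(y/2)+O(\mu)$ in $C^2[-y_1,y_1]$. Hence $A'<0$ on $(0,y_1]$. By the choice of $c_0$, also $A'<0$ on $[y_1,\infty)$. So $0$ is the only critical point.

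For $|y|\ge y_1$ write $A=\operatorname{sech}^2\big((y+\epsilon(y))/2\big)$, with $\epsilon(\pm y_1)=O(\mu)$. Equation (18) gives $\epsilon'=O(\mu A)$ and uniform exponential decay of $A$. Thus $\epsilon$ has limits of size $O(\mu)$ at $\pm\infty$.

Also $a'/a\to\mp\mu$ as $x\to\pm\infty$, so (14) gives $V=o(a)$. This proves (16) and its analogue at $-\infty$.

**Symmetry.** Choose $x_0$ so that the solution $\tilde P(x)=P(2x_0-x)$ has the same coefficient $a_+$ as $P$. Then $W=U-\tilde U=o(e^{-\mu x})$ as $x\to+\infty$. By (2) and (10),
$$|W'-\mathcal AW|\le C_\mu e^{-\mu x}|W|.$$
Since $|e^{y\mathcal A}|\le C_\mu e^{\mu|y|}$, integration from $+\infty$ gives
$$e^{\mu x}|W(x)|\le C_\mu\int_x^\infty e^{-\mu y}\,\big(e^{\mu y}|W(y)|\big)\,dy .$$
Hence $W=0$ for large $x$, and (10) gives $P=\tilde P$. The point $x_0$ is then a critical point of $a$, so $x_0=0$. ∎

## 5. Continuation into the complex plane

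Set
$$r_0(w)=\mu^{-1}\cosh(\mu w/2),\qquad\rho=1/|r_0|,\qquad\lambda=\mu+\rho .$$
The KdV profile $1/(\gamma r_0^2)$ has poles at $\pm i\pi/\mu$. We continue the exact wave to within a fixed distance of them.

**Proposition 6.** *There is a fixed $R$ such that $f$ extends holomorphically to $|\operatorname{Im}w|<\pi/\mu-R$ and satisfies there*
$$f=\frac{1+O(\lambda)}{\gamma r_0^2}.\tag{19}$$

*Proof.* The constants in this proof are independent of $R\ge1$.

**Step 1: elementary estimates.** Let $w=x+it$ with $x\ge0$ and $\Delta=\pi/\mu-|t|>R$. Then
$$\mu^2|r_0|^2=\sinh^2(\mu x/2)+\sin^2(\mu\Delta/2).$$
Thus $\rho$ decreases in $x$. Moreover $|r_0|\asymp x+\Delta$ for $x\le1/\mu$, and $|r_0|\asymp\mu^{-1}e^{\mu x/2}$ for $x\ge1/\mu$. With integrals taken along the horizontal line, it follows that
$$
\begin{gathered}
\rho\le C/R,\qquad |r_0'|+e^{\mu x/2}\le C\lambda|r_0|,\\
\int_x^\infty\lambda\rho^j\le C_j\rho^j\quad(j\ge1),\qquad\int_0^{1/\mu}\lambda^2\le C.
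\end{gathered}\tag{20}
$$
In particular, $\lambda$ is as small as we wish when $R$ is large and $\mu$ is small.

**Step 2: a continuation criterion.** Differentiating the first equation in (9) gives
$$P'=\mathcal V(P):=iD(m_a+m_b)(D)P+iDm_0(D)N(P).$$
The map $\mathcal V:\mathcal X\to\mathcal X$ is entire and bounded on bounded sets. Since $P'\in\mathcal X$, the curve $p(x)=P(x+\cdot)$ is Lipschitz in $\mathcal X$. It is then a $C^1$ solution of $p'=\mathcal V(p)$.

By the existence theorem for holomorphic ODEs in Banach spaces, $p$ extends to a horizontal strip. The strip can be enlarged as long as $p$ stays bounded.

Let $\sigma\in(0,\pi/\mu-R]$ be maximal such that $p$ extends to $|t|<\sigma$ with $\|p\|\le\delta_0$. By analytic continuation, each $p(w)$ solves (6), and $p(w+y)=p(w)(y+\cdot)$ for real $y$.

Define $U(w)$ to be the vector associated with $p(w)$ at the point $0$, and extend $f$ by
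$$f(w)=(\operatorname{sech}(D)p(w))(0).$$
Both are holomorphic. Lemma 4 and the differential equations in (9) hold on every horizontal line in the strip.

In particular $U'=\mathcal AU+O(|U|^2)$. For fixed $t$, vertical integration gives
$$U(x+it)=e^{it\mathcal A}U(x)+O_t(|U(x)|^2).$$
So (16) holds on each horizontal line, with $e^{-\mu w}$ in place of $e^{-\mu x}$.

**Step 3: estimates on a horizontal line.** Fix $|t|<\sigma$. For large $x$ define $r=(\gamma a)^{-1/2}$, with the branch for which
$$r/r_0\to\chi=1+O(\mu),\qquad r'/r\to\mu/2 .$$
The inequalities
$$|r-r_0|\le\tfrac12|r_0|,\qquad|r'-r_0'|\le\lambda|r_0|,\qquad|V|\le\rho^2\tag{21}$$
hold strictly for large $x$. Suppose they hold on $[x_1,\infty)$, where $x_1\ge0$. We will improve all three on this interval.

By (20) and (21), $|a|\asymp\rho^2$ and $|a'|\le C\lambda\rho^2$. By (12),
$$|E|\le C(\lambda^2\rho^4+\rho^2|V|).$$
The vector $\hat V=(b-c_2n_0a^2/\omega^2,\ b'/\omega)$ tends to zero and satisfies
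$$\hat V'=\begin{pmatrix}0&\omega\\-\omega&0\end{pmatrix}\hat V+O(|aa'|+|E|).$$
The linear flow is unitary in the horizontal direction. Integrating from $+\infty$ and using (20), we get
$$|V|\le C\rho^4+C\rho\sup_{[x,\infty)}|V|.$$
Since $\rho$ is small and decreasing, this implies
$$|V|\le C\rho^4,\qquad|E|\le C\lambda^2\rho^4.\tag{22}$$

Multiply (15) by $2a'$ and integrate from $+\infty$. The error is at most $C\int_x^\infty\lambda^3\rho^6\le C\lambda^2\rho^6$. Therefore
$$(a'/a)^2=\mu^2-\gamma a+O(\lambda^2\rho^2),\qquad a''/a=\mu^2-\tfrac32\gamma a+O(\lambda^2\rho^2).$$
Now $r'/r=-\frac12a'/a$ and $r''/r=\frac34(a'/a)^2-\frac12a''/a$. Hence
$$r''=\tfrac14\mu^2r+O(\lambda^2\rho),\qquad\mu^2r^2-4r'^2=1+O(\lambda^2).$$

Put $\xi_\pm=\mu r\pm2r'$. The first equation gives $(e^{-\mu w/2}\xi_+)'=O(\lambda^2\rho)$, and $e^{-\mu w/2}\xi_+\to\chi$. The second says $\xi_+\xi_-=1+O(\lambda^2)$. Thus
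$$\xi_\pm=e^{\pm\mu w/2}\big(1+O(\mu+\lambda^2)\big).$$
Since $\mu r_0\pm2r_0'=e^{\pm\mu w/2}$, we conclude that
$$\mu|r-r_0|+|r'-r_0'|\le C(\mu+\lambda^2)e^{\mu x/2}.$$

For $x\ge1/\mu$ we have $\lambda\le C\mu$, so $|r-r_0|\le Ce^{\mu x/2}$. For $x\le1/\mu$ the same bound follows by integrating $r'-r_0'$ from $1/\mu$ and using (20). Altogether,
$$|r-r_0|\le C\lambda|r_0|,\qquad|r'-r_0'|\le C\lambda^2|r_0|.\tag{23}$$

When $\lambda$ is small, (22) and (23) strictly improve (21). By continuity they hold for all $x\ge0$. Since $a$, $b$ and $r_0$ are even, we obtain on the whole strip
$$\gamma a=r_0^{-2}(1+O(\lambda)),\qquad |V|\le C\rho^4,\qquad |U|\le C\rho^2 .$$

**Step 4: conclusion.** By (10), $\|p(w)\|\le CR^{-2}$ for $|t|<\sigma$. Fix $R$ large enough for Step 3 and so that this bound is at most $\delta_0/2$. Step 2 then forces $\sigma=\pi/\mu-R$.

Finally, (11) gives
$$f=\frac a{\cos\mu}+\frac b{\cosh\omega}+O(|U|^2),$$
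and (19) follows. ∎

## 6. The inner equation

Put $q=e^{-f/2}$ and $q_\pm(w)=q(w\pm i)$. On the real axis,
$$e^{-P}=q_+q_-,\qquad \kappa=i(q_-q_+'-q_+q_-').$$
So the Bernoulli condition reads
$$\tfrac12(1-q_+^2q_-^2)=\frac\alpha2\int_{-1}^1\big(q(w+it)^{-2}-1\big)dt-i\beta(q_-q_+'-q_+q_-').$$
By analytic continuation this holds for $|\operatorname{Im}w|<\pi/\mu-R-1$.

Set $w=i\pi/\mu-is$. Then $d/dw=i\,d/ds$ and
$$r_0=\mu^{-1}\sin(\mu s/2)\to s/2 .$$
By Proposition 6 and Montel's theorem, a subsequence of the functions $f(i\pi/\mu-is)$ converges locally uniformly in $\operatorname{Re}s>R$. The limit is $4/(\gamma_*s^2)+O(|s|^{-3})$, uniformly in this half-plane. It is real for real $s$, because each $f$ is even and real on $\mathbb R$.

The corresponding limit of $q$ contradicts the following proposition, applied with $\beta=\beta_*$ and $c_*=2/\gamma_*$.

**Proposition 7.** *Let $0<\beta<1/3$ and $c_*>0$. There is no function $q$, holomorphic in a right half-plane and real for real $s$, that satisfies*
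$$q(s)=1-c_*s^{-2}+O(|s|^{-3})$$
*uniformly in that half-plane and, with $q_\pm(s)=q(s\mp1)$,*
$$\tfrac12(1-q_+^2q_-^2)=\tfrac12\int_{-1}^1\big(q(s+t)^{-2}-1\big)dt+\beta(q_-q_+'-q_+q_-').\tag{24}$$

*Proof.* For $u$ holomorphic and $O(|s|^{-2})$ in a right half-plane, define
$$\mathcal Bu(k)=\frac1{2\pi i}\int_{s_0-i\infty}^{s_0+i\infty}e^{ks}u(s)\,ds,$$
where $s_0$ is any sufficiently large real number. This function is continuous on $\mathbb R$ and vanishes for $k\le0$.

The transform turns products into convolutions on $[0,k]$. It turns the shift $u\mapsto u(\cdot-t)$ into multiplication by $e^{tk}$, and $-d/ds$ into multiplication by $k$. If $u=O(|s|^{-3})$, the choice $s_0=1/k$ shows that $\mathcal Bu=O(k^2)$ as $k\downarrow0$.

Suppose $q$ exists. We use the two unknowns
$$h=1-q,\qquad g=1-q_+q_-=h_++h_--h_+h_- .$$
Their transforms $H=\mathcal Bh$ and $G=\mathcal Bg$ are real and continuous, and
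$$H(k)=c_*k+O(k^2),\qquad G(k)=2c_*k+O(k^2).\tag{25}$$

In the integrals below, $d=2p-k$, so that $|d|\le k$. Transform the definition of $g$ and symmetrize under $p\mapsto k-p$. This gives
$$2\cosh k\;H(k)=G(k)+\int_0^k\cosh d\;H(p)H(k-p)\,dp.\tag{26}$$

The left side of (24) is $g-g^2/2$. On the right side,
$$q^{-2}-1=\sum_{n\ge1}(n+1)h^n,$$
$$q_-q_+'-q_+q_-'=-h_+'+h_-'+h_-h_+'-h_+h_-' .$$
On a sufficiently remote half-plane, the series converges in the norm $\sup|s^2u(s)|$, and $h'=O(|s|^{-2})$ by Cauchy's estimate. We may therefore transform (24) term by term:
$$
\begin{aligned}
G-\tfrac12G*G={}&\frac{\sinh k}{k}\sum_{n\ge1}(n+1)H^{*n}+2\beta k\sinh k\;H\\
&-\beta\int_0^kd\sinh d\;H(p)H(k-p)\,dp .
\end{aligned}
$$
Use (26) to eliminate the terms linear in $H$. With $L_*(k)=1-(1+\beta k^2)k^{-1}\tanh k$, the result is
$$
\begin{aligned}
L_*(k)G(k)={}&\tfrac12G*G+\frac{\sinh k}{k}\sum_{n\ge2}(n+1)H^{*n}\\
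&+\int_0^k\Big[\frac{\tanh k}{k}+\beta\,(k\tanh k-d\tanh d)\Big]\cosh d\;H(p)H(k-p)\,dp .
\end{aligned}\tag{27}
$$
Because $|d|\le k$, **every kernel in (26) and (27) is positive**.

By (25), $G$ and $H$ are both positive on some maximal interval $(0,k_1)$, where $0<k_1\le\infty$. Equation (27) gives
$$L_*(k)G(k)>0\qquad\text{for every finite }k\in(0,k_1].$$
As shown in Section 3, the condition $0<\beta<1/3$ implies that $L_*$ has a positive zero $\omega_*$ and is positive on $(0,\omega_*)$. Hence $k_1<\omega_*$ and $G(k_1)>0$.

Equation (26) then gives $H(k_1)>0$ as well. By continuity, both functions remain positive beyond $k_1$. This contradicts the maximality of $k_1$. ∎

The sequence in the standing assumption therefore cannot exist, and Theorem 1 is proved. ∎

## References

1. C. J. Amick and J. B. McLeod, A singular perturbation problem in water waves, *Stability Appl. Anal. Contin. Media* 1 (1991).
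2. J. T. Beale, Exact solitary water waves with capillary ripples at infinity, *Comm. Pure Appl. Math.* 44 (1991).
3. A. R. Champneys, J.-M. Vanden-Broeck and G. J. Lord, Do true elevation gravity–capillary solitary waves exist? A numerical investigation, *J. Fluid Mech.* 454 (2002).
4. O. Costin, Nonlinear Stokes phenomena in first or second order differential equations, arXiv preprint (2006).
5. D. G. Crowdy, A new approach to free surface Euler flows with capillarity, *Stud. Appl. Math.* 105 (2000).
6. V. Gelfreich and D. Sauzin, Borel summation and splitting of separatrices for the Hénon map, *Ann. Inst. Fourier* 51 (2001).
7. G. Iooss and K. Kirchgässner, Bifurcation d'ondes solitaires en présence d'une faible tension superficielle, *C. R. Acad. Sci. Paris Sér. I* 311 (1990).
8. G. Iooss and K. Kirchgässner, Water waves for small surface tension: an approach via normal form, *Proc. Roy. Soc. Edinburgh Sect. A* 122 (1992).
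9. M. D. Kruskal and H. Segur, Asymptotics beyond all orders in a model of crystal growth, *Stud. Appl. Math.* 85 (1991).
10. E. Lombardi, Orbits homoclinic to exponentially small periodic orbits for a class of reversible systems. Application to water waves, *Arch. Rational Mech. Anal.* 137 (1997).
11. E. Lombardi, *Oscillatory Integrals and Phenomena Beyond All Algebraic Orders*, Lecture Notes in Math. 1741, Springer, 2000.
12. Y. Pomeau, A. Ramani and B. Grammaticos, Structural stability of the Korteweg–de Vries solitons under a singular perturbation, *Physica D* 31 (1988).
13. S. M. Sun, Existence of a generalized solitary wave solution for water with positive Bond number less than 1/3, *J. Math. Anal. Appl.* 156 (1991).
14. S. M. Sun, Non-existence of truly solitary waves in water with small surface tension, *Proc. R. Soc. Lond. A* 455 (1999).
15. S. M. Sun and M. C. Shen, Exponentially small estimate for the amplitude of capillary ripples of a generalized solitary wave, *J. Math. Anal. Appl.* 172 (1993).
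16. T.-S. Yang and T. R. Akylas, Weakly nonlocal gravity–capillary solitary waves, *Phys. Fluids* 8 (1996).
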